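# Counting triangle-free planar graphs with a system of functional equations in one catalytic variable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count labelled triangle-free planar graphs. Their generating function is determined by two algebraic series, which we parametrize explicitly, and their number on $n$ vertices is asymptotic to $g\,n^{-7/2}\gamma^n n!$. The proof applies the non-linear kernel method for systems of discrete differential equations to edge-coloured planar maps.

**Keywords:** planar graphs, planar maps, catalytic variables, algebraic series, asymptotic enumeration

## 1 Introduction

Labelled planar graphs were counted by Bender, Gao and Wormald [2] and by Giménez and Noy [10], through their decomposition into 3-connected components. This scheme breaks down for the simplest forbidden subgraph, because the components of a triangle-free graph may contain triangles. To our knowledge, the enumeration of triangle-free planar graphs has remained open (see [13] for background). We prove the following.

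**Theorem 1.** *There are positive constants $g,g',\gamma$ such that the numbers of labelled triangle-free planar graphs on $n$ vertices, and of connected ones, are asymptotic to $g\,n^{-7/2}\gamma^n n!$ and $g'n^{-7/2}\gamma^n n!$.*

The enumeration is also exact. Call a red/blue colouring of the edges of a map *valid* if it has no red cycle of length at most 3. Let $h_r(x,\rho,\omega)$ and $h_b(x,\rho,\omega)$ count validly coloured rooted 3-connected planar maps with a red, respectively blue, root edge. Here $x$ marks vertices off the root edge, and $\rho,\omega$ mark red and blue non-root edges. Throughout,
$$D=\rho+\omega,\qquad S=\frac{xD^2}{1+xD}.$$
Let $G(x)$, $C(x)$, $B(x,v)$ be the exponential generating functions of all, connected and 2-connected triangle-free planar graphs. The variable $v$ marks edges, and $B$ includes the single edge. We shall see that
$$\rho=v\exp(S-x\rho^2+h_r/2),\qquad 1+\omega=\exp(S+h_b/2),\tag{1}$$
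$$2v\,\partial_vB=x^2\rho,\qquad C'(x)=\exp\big(\partial_xB(xC'(x),1)\big),\qquad G=e^C.\tag{2}$$
It remains to find $h_r$ and $h_b$. For three parameters $(A,\alpha,u)$, put
$$\begin{gathered}
q=uA,\quad p=A-q,\quad k=\frac{A(\alpha+u)-\alpha(1+\alpha)(1+2\alpha)}{(1-2u)(1+3\alpha)-u^2},\quad d=\alpha+k,\\
\beta_1=\frac{1+d}{p},\quad \beta_2=\frac{k}{A^2},\quad c=d+q(\beta_1+2\beta_2),\quad \sigma=A-\alpha^2-d+2uk,\\
y=pc-d,\quad N=c-d\beta_1+\beta_2(Ac-d),\quad \lambda=1+\alpha+p-q-\frac{q(\beta_1+\beta_2)}c,
\end{gathered}\tag{3}$$
$$x=\frac1y,\quad \tilde r=\frac{\sigma N^2}{y},\quad \tilde w=-\frac{qN^2}{cy},\quad \mu=\frac{\lambda N}{y},\quad J=\sigma(\beta_1-2\alpha\beta_2)-1.\tag{4}$$

**Theorem 2.** *The series $G$ is determined by (1) and (2). The series $h_r,h_b$ are algebraic. They are rationally parametrized by (3), (4) and*
$$\begin{gathered}J^2=\rho\tilde r,\qquad \mu=1+xJ+\tilde w(1+x+xD),\\ h_b=\frac{\omega}{1+\omega}-\tilde w-S,\qquad h_r=1-\tilde w-S+x\rho^2-\frac J\rho .\end{gathered}\tag{5}$$
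*Moreover $\gamma=\exp(\partial_xB(R,1))/R$. Here $R$ is the first value of $x$, along the solution of (1) with $v=1$, at which the equations $p/z^2+q/(z-1)^2=1$ and $(z-1)^2(\beta_1+2\beta_2z)=c$ have a common root $z>1$.*

The key idea is that of Notarantonio and Yurkevich [12], who extended the method of Bousquet-Mélou and Jehanne [4] to systems of discrete differential equations (DDEs). One locates the roots of the Jacobian determinant of the system and duplicates the equations at each root. Valid maps satisfy a system of two DDEs (Lemma 3). Its determinant has three distinct roots, with no deformation needed (Lemma 4). The duplicated equations then force a certain curve to be rational (Proposition 5).

The existence of a growth constant follows from [11]. Triangle-free graphs have been counted in the series-parallel case [7] and in the cubic planar case [14], and uncoloured maps of given girth in [3, 5]. Our treatment of short cycles by correction terms is inspired by [5]. The shape of the parametrization, and the variational argument in Lemma 7, are familiar from the two-matrix model [8]. Universality theorems for catalytic equations [1, 6] require positive coefficients. They do not apply here, since graphs correspond to maps with a *negative* blue weight.

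**Example 1.** The contribution of $K_4$ gives
$$h_b=x^2(\rho^4\omega+8\rho^3\omega^2+10\rho^2\omega^3+5\rho\omega^4+\omega^5)+O(x^3).$$

Section 2 solves the problem for maps. Section 3 proves both theorems, and Section 4 lists further questions.

## 2 The case of two-coloured maps

Maps are rooted at a corner and may have loops and multiple edges. Vertices, red edges and blue edges have weights $x,r,w$. For a word $U$ in the letters $\mathsf r,\mathsf b$, let $[U]$ count valid maps whose root face spells $U$. This series is invariant under cyclic shifts of $U$. We write $*$ for the sum over all words, and set
$$F_\ell=[\mathsf r^\ell],\quad V_\ell=[\mathsf r^\ell*],\quad W(a)=\sum_{\ell\ge0}F_\ell\,a^{-\ell-1},\quad V(a)=\sum_{\ell\ge0}V_\ell\,a^{-\ell-1}.$$
Validity gives
$$W=x/a+x^2r/a^3+O(a^{-5}).\tag{6}$$

**Lemma 3.** *There is a polynomial $P=a/r+\gamma_0+\gamma_1a+\gamma_2a^2$, where the $\gamma_j$ are series in $r,w$ with constant term 1, such that $V_0=x(\gamma_0+xr\gamma_2)$, $V_1=x^2r\gamma_1$, and*
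$$bW-V=Q_1,\qquad (X-1)V+W=Q_2,\qquad\text{where } b=P-W,\ \ X=a+wb.\tag{7}$$
*Here $Q_1,Q_2$ are polynomials in $a$ of degree at most 1.*

*Proof.* Delete the first edge of the root face. For a blue edge this gives $[\mathsf b\mathsf r^\ell]=wV_\ell$.

For the word $\mathsf rU$, either the edge is a bridge, or we obtain a map counted by $[*U]$ with two marked corners. The edge can be put back exactly when the red distance $j$ between these corners is at least 3.

Suppose $j\le2$. Cut along the red path of length $j$ between the corners that is closest to the part spelled by $*$. We obtain two valid maps, the second with root word $\mathsf r^jU$. Conversely, every such gluing is valid. Indeed, a new short red cycle would contain an edge off the path with both ends on it, and this edge would close a short cycle inside one piece.

With the weight of the path removed, the first piece is counted by $V_0/x$ for $j=0$, by $\gamma_1:=V_1/(x^2r)$ for $j=1$, and by a series $\gamma_2$ with constant term 1 for $j=2$. For $j=2$ we must discard the second pieces in which $\mathsf r^2$ is not a path. These begin with a pendant edge and have total weight $xr[U]$. With $\gamma_0:=V_0/x-xr\gamma_2$, we get
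$$\frac1r[\mathsf rU]+\sum_{j=0}^2\gamma_j[\mathsf r^jU]=\sum_{U=U'\mathsf rU''}[U'][U'']+[*U].$$
Take $U=\mathsf r^\ell$, then $U=\mathsf r^\ell\mathsf b$, and use $[*\mathsf r^\ell\mathsf b]=V_\ell-F_\ell-V_{\ell+1}$. Summing over $\ell$ gives (7). ∎

This is a system of two DDEs in the catalytic variable $1/a$. Its Jacobian determinant with respect to $(W,V)$ is
$$\mathsf{Det}=(P-2W)(X-1)+1-wV.$$
Eliminating $V$ gives a curve of degree 3 in $X$:
$$E(a,X):=(wP+a-X)\big((X-1)(X-a)+w\big)-w^2\big((X-1)Q_1+Q_2\big)=0.$$
For the rest of this section let $0<x<1$, $r=t$ and $w=-\theta t$, with $\theta\in[0.4,0.6]$ and $t>0$ small. There are at most exponentially many maps of each size. Hence $W,V$ converge for $|a|>R_0$, with $R_0=O(\sqrt t)$.

**Lemma 4.** *The curve $E=0$ has singular points above three distinct values of $a$.*

*Proof.* As $t\to0$ we have $t\,\mathsf{Det}(a)\to a((1-\theta)a-1)$ and $t^3\mathsf{Det}(a/t)\to a^2(1+a)(1-\theta-\theta a)$, locally uniformly for $a\ne0$. By Hurwitz's theorem, $\mathsf{Det}$ has roots asymptotic to $1/(1-\theta)$, $-1/t$ and $(1-\theta)/(\theta t)$.

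Along the solution, $\partial_XE=-w\,\mathsf{Det}$. Differentiating $E(a,X(a))=0$ shows that $E=\partial_XE=\partial_aE=0$ at each of the three roots. ∎

**Proposition 5.** *There is a real point $(A,\alpha,u)$ at which (3) and (4) give the prescribed $x$ and*
$$r=\tilde r/\mu^2,\qquad w=\tilde w/\mu^2,\qquad V_0=x\mu,\qquad V_1=x^2J.$$
*As $t\to0$, we have $A\sim1/(xt)$, $u\sim\theta t$, $\alpha\to0$ and $k>0$.*

*Proof.* Above $a=\infty$ the curve has three unramified branches:
$$X=a+wP-wx/a+\cdots,\qquad X=a+O(1/a),\qquad X=1+w/a+\cdots.$$
Their sum is a polynomial, so their coefficients of $1/a$ are $-wx$, $w(x-1)$ and $w$. None of these vanishes, so no branch is a polynomial, and $E$ is irreducible.

The discriminant of $E$ has degree 10 in $a$, and the three singular points account for at least 6 of its zeros. The projection to $a$ thus has total ramification at most 4. By Riemann–Hurwitz the curve is rational.

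Choose the coordinate $z$ that equals $\infty,0,1$ on the three branches, in this order. It is real by uniqueness. Since $b=(X-a)/w$ vanishes at $z=0$, we can write
$$a=s\Big(z+\alpha+\frac pz+\frac q{z-1}\Big),\qquad b=\frac xs\Big(\beta_2z^2+\beta_1z+\frac{cz}{z-1}\Big).\tag{8}$$
Put $A=p+q$, $u=q/A$, $\sigma=xr/s^2$ and $d=c-q(\beta_1+2\beta_2)$. The expansion of the third branch says that $X(1)=1$ and that
$$b-1/(1-X)\ \text{ is regular at } z=1.\tag{9}$$
This gives $w=-qs^2/(xc)$, $s=1/\lambda$ and $1/x=pc-d$.

At $z=\infty$ we have $b=P(a)-W$. Multiply by $(a/s-\alpha)^{j-1}da$ for $j=1,\dots,4$, take residues, and use (6). After integration by parts,
$$\begin{aligned}
2\beta_2q+\beta_1A-c&=1,\\
\beta_2(2q+A^2)+\beta_1q-c&=-\alpha,\\
2\beta_2q(1+2A)+\beta_1(q+A^2)-c(A+1)&=\alpha^2+\sigma,\\
\beta_2(2q+6Aq+3q^2+2A^3)+\beta_1q(1+3A)-c(q+2A+1)&=-\alpha^3-3\alpha\sigma.
\end{aligned}$$
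This system is linear in $\beta_1,\beta_2,c,\sigma$, and its solution is (3). Taking polynomial parts gives
$$P=\tfrac xs\big(\beta_2(a/s-\alpha)^2+\beta_1(a/s-\alpha)+c-2\beta_2A\big).$$
By Lemma 3,
$$V_0/x=P(0)+xr\,[a^2]P,\qquad V_1/x^2=r\,[a]P-1,\tag{10}$$
and these equal $\mu$ and $J$ of (4).

It remains to estimate the parameters. On $|a|>R_0$ the function $sz=a-s\alpha-s^2A/a+\cdots$ is univalent and omits $0$ and $s$. For such functions, the coefficient of $1/a$ has modulus at most $R_0^2$, and omitted values lie within $2R_0$ of the constant term [15, Ch. 1]. So $s,s\alpha=O(\sqrt t)$ and $s^2A=O(t)$. Comparison with $P$ gives
$$x\beta_2/s^3=\gamma_2,\qquad x\beta_1/s^2\sim1/t,\qquad xc/s=P(s\alpha)+2\gamma_2s^2A=O(t^{-1/2}).$$
Then $X(1)=1$ yields $sA\to1$, so $s=O(t)$. Next (9) yields $xc/s\to1$, so $u\sim-w$ and $s\alpha=o(t)$. Finally the first linear equation gives $s\sim xt$. The claims follow. ∎

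For general $(A,\alpha,u)$, we define $s=1/\lambda$, define $a,b$ by (8), and set
$$\Pi(A,\alpha,u)=(x,r,w)=(1/y,\ \tilde r/\mu^2,\ \tilde w/\mu^2).$$
Properties (9), (10) and $b=P(a)-x/a-x^2r/a^3+O(a^{-5})$ then hold identically.

## 3 Proofs of Theorem 1 and Theorem 2

We start with the exact formulas. Recall [16, 17] that a two-pole network is, in a unique way, one of the following:

- an edge;
- a series composition of non-series networks;
- a parallel composition of non-parallel networks;
- a rooted 3-connected map whose non-root edges are replaced by networks.

For graphs, parallel compositions are unordered and mirror images are identified. We regard all edges of a graph as red.

Let $\rho$ count valid networks with a red edge between the poles, and $\omega$ the other valid networks. Among the latter, let $\omega'$ count those whose poles are at red distance at least 3.

Series compositions are unconstrained and are counted by $S$. Those with red distance 2 are counted by $x\rho^2$. A parallel composition is constrained only if it contains the red edge, in which case the other parts have red distance at least 3. In the last case, colour an edge red when its network is counted by $\rho$. Then the valid networks are counted by $h_b$, and those with red distance at least 3 by $h_r$.

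For graphs this gives (1), and (2) is the usual block decomposition. For maps with edge weights $\tilde r,\tilde w$ it gives
$$\frac1{1+\omega}=1-\tilde w-S-h_b,\quad \frac1{1+\omega'}=1-\tilde w-S+x\rho^2-h_r,\quad \rho=\tilde r(1+\omega')^2.$$
A rooted map is obtained from its root block by inserting a map in each corner. With $\mu=V_0/x$, $\tilde r=r\mu^2$ and $\tilde w=w\mu^2$, this yields
$$V_1=x^2\tilde r(1+\omega'),\qquad V_0-x-V_1=\tilde w(x+x^2+x^2D).$$
With $J=V_1/x^2$, these relations are (5).

Let $\Gamma$ be the rational map $(A,\alpha,u)\mapsto(x,\rho,\omega)$ given by (4) and the first line of (5). Let $\mathcal D$ be the interior of the domain of absolute convergence of $h_b$, which dominates $h_r$. Solving (5) for $\tilde w,J,\tilde r,\mu$ defines an analytic map $\Theta:(x,\rho,\omega)\mapsto(x,r,w)$ on the part of $\mathcal D$ where no denominator vanishes.

At the points of Proposition 5, the relations (5) hold and
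$$\Theta\circ\Gamma=\Pi.\tag{11}$$
The image of these points under $\Pi$ contains an open set, so they form a set of positive measure. Hence (5) and (11) hold on an open set. This proves Theorem 2, except for the description of $\gamma$.

For the asymptotics we must locate the first singularity. Let $\mathcal K$ be the region
$$A\ge5,\qquad -\tfrac14\le\alpha\le\tfrac12,\qquad 0\le u\le\tfrac19,\qquad k\ge0.$$
Call a point of $\mathcal K$ *admissible* if $y\ge20/3$, $-1/20\le\tilde w<0$ and $0<\tilde r\le1.11$.

From now on $z$ denotes the root greater than 1 of $p/z^2+q/(z-1)^2=1$, that is, of $a'$. Put $\bar z=z-1$ and $\eta=q/\bar z^2$. Then
$$p=(1-\eta)z^2,\quad A=z^2-\eta(2z-1),\quad \sqrt A\le z\le A/2,\quad \eta\le uz^2/\bar z^2<\tfrac12.$$
The bound $z\le A/2$ holds because $4(1-u)/A+4uA/(A-2)^2<1$. At any zero $\zeta$ of $a'$,
$$(\zeta-1)^2b'(\zeta)=\frac xs\big(1-\varphi(\zeta)\big),\quad \varphi(\zeta):=(1+d)\frac{2\zeta-1}{\zeta^2}-2\beta_2\big(\zeta(\zeta-1)^2-q\big).$$

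**Lemma 6.** *Consider admissible points.*

1. *If $\varphi(z)\le1$, the point is interior to $\mathcal K$.*
2. *The functions $a',b'$ have no common zero, except possibly $z$.*
3. *If $x$ is small enough, then $\varphi(z)<1$. If $x$ and $\tilde r$ are bounded below, then $A$ is bounded.*

*Proof.* Let $K>0$ be the denominator of $k$. The quantity $K(A/3-1/4-d)$ increases with $A$, since $K/3-\alpha-u>0.03$, and decreases with $u$. At $A=5$, $u=1/9$ it equals $0.528\ldots-(1.459\ldots)\alpha+\frac23\alpha^2+2\alpha^3$, which is positive on $[-\frac14,\frac12]$. Hence
$$d\le A/3-1/4,\qquad \sigma\ge 2A/3.$$
From (3),
$$y=(A-1)d+q+2u(1-u)k,\qquad pN=y-d^2+p\beta_2(y+qc).$$
If $d\ge0$, then $d^2/y\le d/(A-1)$ and $p\beta_2\ge(1-u)d/A-1/(2A)$. If $d<0$, then $d^2/y<0.01$. Also $y/c\ge p-1$. In both cases
$$\Lambda:=\frac{AN^2}{cy}\ge\Big(1-\frac1A\Big)\Big(1-\frac1{2A}-\frac1{27}-\frac1{3(A-1)}\Big)^2\ge0.486.$$
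Since $|\tilde w|=u\Lambda$ and $\tilde r=\Lambda c\sigma/A$, we obtain $0<u<0.103$ and $d\le c\le3.5$.

(1) The faces $u=0$ and $u=1/9$ have just been excluded. The face $\alpha=-1/4$ is empty, since $k<0$ there. On $k=0$ we have $y=\alpha^2(3+2\alpha)\le1$, and on $A=5$ we have $y<6.6$.

On the face $\alpha=1/2$ we have $k\ge(A-3)(1+4u)/5$, so $d\ge A/5-1/10$. If $A\ge10.8$, then
$$\tilde r\ge\Lambda d(A-\tfrac14-d)/A\ge0.7\cdot2.06\cdot0.786>1.11.$$
Suppose $A\le10.8$, so that $z\le5.4$. The inequality $A^2\ge z^4-2\eta z^2(2z-1)$ gives
$$\varphi(z)\ge\frac{3(2z-1)}{2z^2}+\frac{k(1-2\eta)}{A^2}\,z(3z-2).$$
By concavity in $u$, we have $(1+4u)(1-2uz^2/\bar z^2)\ge\frac{13}9\big(1-\frac{2z^2}{9\bar z^2}\big)$. Moreover $\frac{13(A-3)}{45A^2}\ge\frac1{52}$. With $z=2+\tau$, it follows that
$$468z^2\bar z^2(\varphi(z)-1)\ge266+392\tau-166\tau^2-278\tau^3+175\tau^4+184\tau^5+21\tau^6>0.$$
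So $\varphi(z)>1$ on this part of the face.

(2) Taking imaginary parts shows that a non-real zero of $a'$ has real part in $(0,1)$. The three zeros of $b'$ sum to $2-\beta_1/(2\beta_2)<0$, and one of them is real and exceeds 1. So non-real zeros of $b'$ have negative real part. (If $\beta_2=0$, all zeros are real.)

The only real zero of $a'$ besides $z$ is some $\zeta\in[-\sqrt A,0)$, and
$$\varphi(\zeta)\le-\frac3{2\sqrt A}+\frac kA\Big(3+\frac2{\sqrt A}+2u\Big).$$
This is less than 1: use $k\le A/3$ for $A\le100$, and $k\le3.75$ otherwise.

(3) We have $y\le3.5A+1$ and $\varphi(z)\le9/\sqrt A$, which gives the first claim. If $y$ is bounded, then $pN=O(1)$, so $\tilde r=O(1/A)$. ∎

**Lemma 7.** *Let $\pi$ be an admissible point with $\lambda\ne0$. If $\varphi(z)<1$, then $\Pi$ is a local diffeomorphism at $\pi$. If $\varphi(z)=1$, there are analytic coordinates $(x,w,\xi)$ near $\pi$, with $\xi(\pi)=0$, in which $r=r_c(x,w)\pm\xi^2$. In these coordinates $\mu$ and $J$ have no linear term in $\xi$, and $J$ has a non-zero cubic term at $\pi$.*

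*Proof.* Write $\zeta$ for the variable in (8). Let $\delta$ be a variation of the parameters with $\delta x=\delta w=0$, and put
$$\Omega=a'\,\delta b-b'\,\delta a=X'\,\delta b-b'\,\delta X.$$
By (9), $\Omega$ is regular at $\zeta=1$, and it has at most a simple pole at $0$. At infinity,
$$\Omega=a'\big((\delta P)(a)-x^2\delta r\,a^{-3}+O(a^{-5})\big),$$
which has no residue. So $\Omega=\Phi'$ for a polynomial $\Phi$ of degree at most 3, and
$$\Phi=U(a)+\tfrac12x^2\delta r\,a^{-2}+O(a^{-4}),\qquad U'=\delta P.$$
Write $\Omega=v_1+v_2\zeta+v_3\zeta^2$ and $\hat a=a/s-\alpha$. Expand $U$ in the basis $1,\ \hat a,\ \hat a^2/2,\ \hat a^3/3-A\hat a$, and compare the coefficients of $\zeta^{-1},\zeta^{-2},\zeta^{-3}$:
$$\begin{pmatrix}A&q&q\\q&q+\frac{A^2}2&q+Aq\\q&q+Aq&q+\frac{A^3}3+Aq+q^2\end{pmatrix}\begin{pmatrix}v_1\\v_2\\v_3\end{pmatrix}=-\frac{x^2\delta r}{2s^2}\begin{pmatrix}0\\1\\-2\alpha\end{pmatrix}.$$
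The matrix is positive definite, as one sees by subtracting $q$ from every entry. Hence $\Omega=\delta r\cdot\Omega_0$ and $\delta P=\delta r\cdot P_0$, where $\Omega_0,P_0$ are analytic in the parameters.

If $\delta r=0$, then $(\delta a,\delta b)=\chi\cdot(a',b')$ for a rational function $\chi$. It vanishes at $0$ and $1$, is $O(\zeta)$ at infinity, and has poles only at common zeros of $a',b'$. If $\varphi(z)<1$, Lemma 6 forces $\chi=0$, so $d\Pi$ is injective.

Now let $\varphi(z)=1$. We need two non-vanishing statements.

First, $\Omega_0(z)\ne0$. Put $q'=q(1-u)$, $H_1=A^2/2+q'$, $H_2=Aq+q'$ and $H_3=A^3/3+Aq+q^2+q'$. Solving the linear system shows that $\Omega_0(z)$ is a non-zero multiple of
$$(H_3+2\alpha H_2)(z-u)-(H_2+2\alpha H_1)(z^2-u).$$
Regard this expression as affine in $\alpha$. At $\alpha=-1/4$ both summands are positive. At $\alpha=1/2$ it is positive because $(z^2-u)/(z-u)\le0.527A$ and $0.527A(H_1+H_2)<A^3/3+2Aq$.

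Second, $a'''b''-a''b'''\ne0$ at $z$. Using $c=\bar z^2(\beta_1+2\beta_2z)$, this quantity is a positive multiple of
$$(1-\eta)(\beta_1+2\beta_2z)-\beta_2\big(z^2-(1-\eta)(2z-1)\big).$$
We have $(1-\eta)\beta_1>\beta_2A^2/z^2\ge\beta_2(z^2-2\eta(2z-1))$. So the display exceeds $\beta_2\big((1-\eta)(4z-1)-2\eta(2z-1)\big)\ge0$.

Since $a'(z)=b'(z)=0$, we have $\Omega(z)=0$. Thus every variation with $\delta x=\delta w=0$ has $\delta r=0$. It is then determined by $\chi$, which is a multiple of $\zeta(\zeta-1)/(\zeta-z)$. So these variations form a line, and $x,w$ extend to coordinates $(x,w,\xi)$.

Take $\delta=\partial_\xi$ and differentiate $\Omega=\delta r\cdot\Omega_0$ at $\zeta=z$:
$$\partial_\xi^2r\cdot\Omega_0(z)=\tfrac12(\operatorname{Res}_z\chi)^2\,(a'''b''-a''b''')(z)\ne0.$$
The Morse lemma gives the stated form of $r$. By (10) and $\partial_\xi P=\partial_\xi r\cdot P_0$, the functions $\mu,J$ have no linear term.

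Finally, rescale $\Phi$ to $\Phi_0=U_0(a)+a^{-2}+O(a^{-4})$, so that $U_0'=2P_0/x^2$. At $\pi$,
$$\delta\Phi_0-\chi\Phi_0'=(\delta U_0)(a)+O(a^{-4}).$$
Multiply by $d\Phi_0$ and apply the residue theorem. We get $2[a^2]\delta U_0=\operatorname{Res}_z\chi\cdot\Phi_0'(z)^2\ne0$. So $[a]P$, and hence $J$, has a non-zero cubic term. ∎

We now follow the solution $\mathbf p(x)=(x,\rho(x),\omega(x))$ of (1) with $v=1$. Its coordinates increase with $x$, and $\rho\ge1$. Put $L=\log(1+\omega)=S+h_b/2$, $\kappa=J/\rho$ and $S'=\partial_DS$. By (1) and (5),
$$-\tilde w=h_b/2+L-1+e^{-L}\in(0,\ h_b/2+L^2/2],\qquad 0<\kappa\le1+|\tilde w|-\log\rho.\tag{12}$$
The positivity of $\kappa$ comes from $\kappa=(1+\omega)^{-1}+x\rho^2+h_b-h_r$. In particular $\rho\kappa\le e^{|\tilde w|}$ and $\tilde r=\rho\kappa^2\le e^{2|\tilde w|}$.

We have $\partial_\omega h_r=\partial_\rho h_b$, since both count maps with one marked edge of each colour. So the following matrix is symmetric:
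$$M=\begin{pmatrix}\frac\kappa{2\rho}+2x\rho-S'-\partial_\rho h_r&-S'-\partial_\rho h_b\\-S'-\partial_\rho h_b&(1+\omega)^{-2}-S'-\partial_\omega h_b\end{pmatrix}.$$

**Lemma 8.** *If $\mathbf p(x)\in\mathcal D$, then $x<0.15$. If $x\le0.15$, $M$ is positive semidefinite, $D\le1.4$ and $|\tilde w|\le0.05$, then the last two inequalities are strict.*

*Proof.* There are $4^{n+o(n)}$ three-connected quadrangulations with $n$ vertices that are radial maps of 3-connected maps [16]. In each, colour a spanning tree red, colour the other edges freely, and add at most one blue diagonal per face. The result is valid and 3-connected, and its red edges determine which edges are diagonals. So convergence requires $4x\rho D(1+2\omega)\le1$.

At $x=0.15$, the inequality $\log(1+\omega)\ge S$ with $D\ge1+\omega$ forces $\omega>0.2$. The product then exceeds $1.008$, which proves the first claim.

For the second claim, note that $S\le0.243$, $L\le0.3$ and $\omega\le0.4$. Put $\nu=xD/(1+xD)=S/D<0.174$. Then $S'=2\nu-\nu^2$, and $x\rho\le\nu$ because $\omega\ge S$. Evaluating $M$ on the vector $(\rho,1)$ gives
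$$2\rho\,\partial_\rho h_b+\partial_\omega h_b\le0.526+e^{-2L}-6\nu+4\nu^2\le0.526+e^{-2L}-3.78S.\tag{13}$$

Every monomial $\rho^i\omega^j$ of $h_b$ has $i+j\ge5$. If $j=0$, then $i\ge10$. Indeed, the map then has at most two triangular faces, so by Euler's formula it has at least six vertices of degree 3. It is not the prism, so it has at least 7 vertices and 11 edges. The left side of (13) is therefore at least $\min(20,\,8+1/\omega)\,h_b$.

We claim that $h_b<0.1-L^2$. This is immediate if $\omega\le1/12$. Otherwise, using $S=L-h_b/2$ and $1/\omega\ge1/L-1/2$, we get
$$(5.6+1/L)\,h_b\le1.526-5.78L+2L^2.$$
If $h_b\ge0.1-L^2$, this implies $0.1/L+4.78L-7.6L^2\le0.966$. But the left side is at least $0.1/L+2.5L\ge1$. The claim follows, and (12) gives $|\tilde w|<0.05$.

The claim also gives $L+L^2/2<S+0.05$, so $L<0.26$. If $D=1.4$, then $\rho>1.1$, and (1) gives $L\ge\log\rho+x\rho^2>0.095+1.21x$. Hence $S-1.324x>0.049$. However, $1.96x/(1+1.4x)-1.324x<0.045$ on $[0,0.15]$, a contradiction. ∎

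We also need the Jacobian matrix $M_1$ of the logarithms of the equations (1) with respect to $(\rho,\omega)$. It satisfies
$$M_1-\tfrac12M=\operatorname{diag}\Big(\frac{4-\kappa}{4\rho}+x\rho,\ \frac1{1+\omega}-\frac1{2(1+\omega)^2}\Big)-\frac{S'}2\begin{pmatrix}1&1\\1&1\end{pmatrix}.$$
Under the hypotheses of Lemma 8, the entries of the diagonal matrix exceed $0.459$, and $S'<0.317$. So the eigenvalues of $M_1$ exceed $0.14$. Its off-diagonal entries are negative, so $M_1^{-1}$ has positive entries.

**Lemma 9.** *There is $R\le0.15$ with the following properties. For small $x_0>0$ and $x_0\le x<R$, the series $\rho,\omega$ converge, $\mathbf p(x)\in\mathcal D$, and the hypotheses of Lemma 8 hold. Moreover $\mathbf p(x)=\Gamma(\pi(x))$ for a continuous path of admissible points with $\varphi(z)<1$, near which (5) and (11) hold. As $x\to R$, $\pi(x)$ tends to an admissible point with $\varphi(z)=1$ and $\lambda\ne0$.*

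*Proof.* We lift paths through $\Pi$. The identities (5) and (11) persist along a lift by analytic continuation.

Fix $x_0$ small. The map $(\rho,\omega)\mapsto(\tilde r,\tilde w)$ is then close to $(\rho/(1+\omega)^2,\ \omega/(1+\omega))$. So we can join a point of Proposition 5 to $\mathbf p(x_0)$ inside $\mathcal D$, along a segment of the $(\tilde r,\tilde w)$-plane that satisfies the admissibility bounds. By Lemmas 6 and 7, the lift stays in a compact set, avoids the boundary of $\mathcal K$, and keeps $\varphi(z)<1$. It therefore reaches $\mathbf p(x_0)$.

Let $R$ be the supremum up to which all the stated properties hold. By (11), $d\Theta$ is invertible along the path. Differentiating (5) shows that this is equivalent to the invertibility of
$$M-\frac{2x}{1-\tilde w(1+x+xD)}\,\mathbf s\,\mathbf s^{T},\qquad \mathbf s=(\kappa/2+\tilde w,\ \tilde w)^T.$$
This matrix is positive definite at $x_0$, hence along the whole path. So $M$ is positive definite too. This bounds the first derivatives of $h_r,h_b$ in $\rho,\omega$. As $\mu>0.9$, the determinant of $d\Theta$ is bounded.

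By Lemma 8, the strict bounds on $D$ and $\tilde w$ hold at $R$. By Lemma 6, the limit points of $\pi(x)$ exist and are interior to $\mathcal K$. They have $\lambda\ne0$, since $r=\sigma y/\lambda^2$ stays bounded. They form a connected subset of a fibre of $\Pi$, so by Lemma 7 there is only one.

Suppose that $\varphi(z)<1$ at this point. Then $d\Pi$ is invertible there, and so is $d\Gamma$, because $\det d\Theta$ is bounded. So $h_b$ extends analytically to $\mathbf p(R)$, and $\mathbf p(R)\in\mathcal D$ by Pringsheim's theorem. Since $M_1$ is invertible, $\rho$ and $\omega$ extend analytically past $R$, and therefore converge beyond $R$. All the properties then persist beyond $R$, a contradiction. ∎

*Proof of Theorem 1 and of the formula for $\gamma$.* Use the coordinates of Lemma 7 at the limit point. By (5), none of $\rho,\omega,h_r,h_b$ has a linear term in $\xi$.

We use the following observation. Suppose that three such functions $f_1,f_2,f_3$ have independent differentials with respect to $(x,w,\xi^2)$. Inverting their even parts gives an analytic $\Delta$ with $d\Delta\ne0$ and $\Delta(f_1,f_2,f_3)=\xi^2(1+O(\xi))$. Take $\sqrt\Delta$ and two of the $f_i$ as coordinates, and separate even and odd parts. Every function without linear term then takes the form $f+g\Delta^{3/2}$, with $f,g$ analytic in $(f_1,f_2,f_3)$.

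Since $\det d\Theta$ is bounded along the path, the observation applies to $(x,\rho,\omega)$. Thus, near $\mathbf p(R)$,
$$h_r=f_r+g_r\Delta^{3/2},\qquad h_b=f_b+g_b\Delta^{3/2}.$$
The coefficients $g_r,g_b$ do not both vanish at $\mathbf p(R)$. Otherwise (5) would express $J$ as an analytic function of $(x,r,w)$ up to $O(\xi^4)$, contrary to Lemma 7.

Along the path, the Hessians of $h_r,h_b$ have non-negative entries, and their leading terms are $\frac34g\,\Delta^{-1/2}\,d\Delta\otimes d\Delta$. So $g_r,g_b\ge0$ at $\mathbf p(R)$, and the partial derivatives of $\Delta$ have a common sign. They are non-positive, since $\Delta$ is positive on the path and tends to 0.

A 3-connected map with $n$ vertices has at least $3n/2$ edges. Hence, coefficientwise,
$$(x\partial_x)^jh\le\big(\tfrac23(\rho\partial_\rho+\omega\partial_\omega)\big)^jh\qquad(h=h_r,h_b;\ j=1,2).\tag{14}$$
The case $j=2$ shows that $\partial_\rho\Delta$ and $\partial_\omega\Delta$ do not both vanish.

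Now define $v$ by the first equation of (1), and let $Z=\log(1+\omega)-S-h_b/2$. As $M_1$ is invertible, the observation applies to $(x,v,Z)$. On $Z=0$ we obtain, near $(R,1)$,
$$\rho(x,v)=f(x,v)+g(x,v)\,\Delta_1(x,v)^{3/2}.$$
Here $g(R,1)$ is the first entry of $\frac12M_1^{-1}(g_r,g_b)^T$, so it is positive. Both partial derivatives of $\Delta_1$ are negative, since $\rho$ and $\omega$ have positive derivatives in $x$ and $v$.

For $v_0<1$ close to 1, Pringsheim's theorem shows that $\rho(x,v_0)$, and hence $B(x,v_0)$, converges beyond $R$. Integrating (2) from $v_0$ to 1 gives
$$B(x):=B(x,1)=f_1(x)+g_1(x)(1-x/R)^{5/2},\qquad g_1(R)\ne0,$$
with $f_1,g_1$ analytic at $R$.

Next we check that $RB''(R)<1$. By (13) and (14), $x\partial_xh_b\le0.51$. Differentiating (1) then shows that both entries of $M_1(x\rho',x\omega')^T$ are at most $1/2$ in absolute value. So $x\rho'\le5.1$. A 2-connected graph with $n\ge4$ vertices and $m$ edges satisfies $n(n-1)\le\frac32m(n-2)$. Hence $B''\le1+\frac34x\rho'$, and $RB''(R)<0.73$.

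The series $F=xC'(x)$ is the inverse of $F\mapsto Fe^{-B'(F)}$, whose derivative is positive on $[0,R]$. So $F$ has radius of convergence $1/\gamma=Re^{-B'(R)}$. It has an expansion there in powers of $(1-\gamma x)^{1/2}$ whose first singular term has exponent $3/2$.

At the other points of the circle of convergence, $|F|<R$ by aperiodicity, and $|FB''(F)|<1$. So $F$ is analytic there by the implicit function theorem. Therefore $C$ and $G=e^C$ have a unique dominant singularity, of exponent $5/2$. The transfer theorem [9, Ch. VI] completes the proof. ∎

**Example 1 (cont.).** The point $(A,\alpha,u)\approx(9.5476,\,0.300934,\,0.005543)$ has $\varphi(z)=1$ with $z\approx3.1$. It gives $x\approx0.0764$, $\rho\approx1.053$, $\omega\approx0.101$ and $h_b\approx0.0026$, of which $K_4$ contributes about half. This point is close to the curve (1). Interpolation from nearby points suggests $R\approx0.082$ and $\gamma\approx13$. These decimal values are not certified and are not used in the proofs.

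## 4 Summary and future work

The argument has three steps:

1. Record by a colouring which edges of a 3-connected component can lie in a triangle, and write a system of DDEs for the coloured maps.
2. Use the roots of $\mathsf{Det}$ to show that the associated curve is rational.
3. Follow the graph equations on the parametrization until the curve acquires a cusp.

**Future work.**

1. Compute certified values of $\gamma$, $g$ and $g'$.
2. Derive limit laws for the number of edges and for the size of the largest block from the bivariate expansion of $\rho(x,v)$.
3. Count planar graphs of girth at least 5. This requires more colours, and we do not know whether the corresponding series are algebraic.
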